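\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{corollary}[lem]{Corollary}
\numberwithin{equation}{section}
\parskip=\medskipamount

\newcommand{\C}{{\mathbb C}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bG}{\overline\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
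\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[]{Subexponential torsion growth in regular towers of hyperbolic
3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed arithmetic hyperbolic 3-manifold with an exhausting tower
of regular finite coverings in which the torsion of the first homology grows
subexponentially in the volume. We also construct such a tower over every
oriented cusped hyperbolic 3-manifold of finite volume. Hence the conjecture
that the growth rate equals $1/(6\pi)$ in every exhausting regular tower is
false.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\bs\bH^3$ be an oriented hyperbolic 3-manifold of finite volume.
Write $t(M)$ for the order of the torsion subgroup of $H_1(M;\Z)$. By a
\emph{tower} over $M$ we mean a sequence $M_j=\Gamma_j\bs\bH^3$, where
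$\Gamma_1\supset\Gamma_2\supset\cdots$ are normal subgroups of finite index in
$\Gamma$ with trivial intersection. This paper is concerned with the growth of
$t(M_j)$ as $j\to\infty$.

With nontrivial coefficients, torsion is known to detect the volume. For closed
$M$, M\"uller \cite{Mu} proved that the Reidemeister torsion of the
representation $\Sym^m$ of $\SL(2,\C)$ satisfies
\[
-\log\tau_M(\Sym^m)=\frac{\vol(M)}{4\pi}m^2+O(m).
\]
For arithmetic manifolds, Marshall and M\"uller \cite{MM} derived from this the
growth of torsion in cohomology as $m\to\infty$. Bergeron and Venkatesh
\cite{BV} proved exponential growth in coverings for a fixed strongly acyclic
coefficient system. For trivial coefficients the expected formula is
\begin{equation}\label{conj}
\lim_{j\to\infty}\frac{\log t(M_j)}{\vol(M_j)}=\frac1{6\pi}.
\end{equation}
It is conjectured in \cite{BV} for congruence towers over closed arithmetic
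manifolds. L\"uck \cite[Conjecture 1.12]{Lu2} conjectured it for every tower
over every closed $M$, as a case of a statement on aspherical manifolds. L\^e
\cite{Le2} proved that $1/(6\pi)$ is an upper bound in every tower, with or
without cusps. We show that the matching lower bound fails.

\begin{theo}\label{closed}
There exist a closed, oriented, arithmetic hyperbolic 3-manifold $M$ and a tower
$(M_j)$ over $M$ such that
\begin{equation}\label{zero}
\lim_{j\to\infty}\frac{\log t(M_j)}{\vol(M_j)}=0.
\end{equation}
\end{theo}

The manifold $M$ covers a compact Coxeter prism defined over $\Q(\sqrt2)$. In
the presence of cusps no special choice is needed.

\begin{theo}\label{cusped}
Let $M$ be any oriented, noncompact hyperbolic 3-manifold of finite volume. Then
there is a tower $(M_j)$ over $M$ which satisfies \eqref{zero}. It can be chosen
so that every finite covering of $M$ is covered by some $M_j$.
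\end{theo}

This applies, for instance, to all hyperbolic knot complements. From Theorem
\ref{closed} we obtain

\begin{corollary}
L\"uck's conjecture on torsion growth is false for closed hyperbolic
3-manifolds. The conjecture of Bergeron and Venkatesh becomes false if the
congruence condition is dropped, even for regular coverings.
\end{corollary}

Neither theorem contradicts the congruence conjecture itself. Nor do they
contradict L\^e's conjecture \cite[Conjecture 1]{Le2} that \eqref{conj} holds for
\emph{some} sequence of coverings.

The closest earlier result is due to Guo \cite{Gu}. Over certain cusped
manifolds built from right-angled ideal polyhedra, Guo finds nested coverings
with trivial intersection which are link complements in $S^3$, and so have no
torsion. Those coverings are obtained by repeated doubling and are not claimed
to be regular over the base, and closed manifolds are not treated. Brock and
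Dunfield \cite{BD} found integral homology spheres which converge to $\bH^3$ in
the sense of Benjamini and Schramm, but these are not coverings of a fixed
manifold. For aspherical manifolds of high dimension, Avramidi, Okun and Schreve
\cite{AOS} showed that L\"uck's conjecture is incompatible with the Singer
conjecture. The related determinant approximation conjecture for general groups
was disproved by Kammeyer \cite{Ka}. That a positive first Betti number may
suppress torsion is suggested by the regulator in the Cheeger--M\"uller formula
and by experiments; see \cite{BSV} and \cite[\S4]{BD}.

Our proofs use this last effect. We pass to an infinite regular covering $X$
which contains compact surfaces of a special kind. They are boundary tori in
Theorem \ref{cusped}. In Theorem \ref{closed} the manifold $X$ is nonorientable
and they are one-sided orientable surfaces. They force the Alexander modules of
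the compact quotients of $X$ to have positive rank. The first nonzero Alexander
polynomial is then a greatest common divisor of many minors. We prove that it
equals $1$ for a suitable quotient, with one variable for each member of a family
of closed surfaces. By a theorem of L\^e \cite{Le1}, the corresponding abelian
coverings have subexponential torsion.

The variable of a surface is absent from the polynomial if the twisted first
homology of the surface injects into that of the manifold. The Euler
characteristic shows only that these maps are not all zero. The main point is
therefore a dichotomy: over a skew field of Malcev--Neumann series, the maps are
either all injective or all zero. For the prism this follows from the
integrality of dimensions over skew fields, because the surface can be taken to
have Euler characteristic $-1$. For a general cusped manifold we use books of
$I$-bundles to show that the kernel can be cut along a filling system of
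geodesics, and then we compute the commutator of two cuts. The use of iterated
abelian coverings together with skew fields follows Agol \cite{Ag1} and Kielak
\cite{Ki}. The closed example is an instance of the reflection group
construction of Davis \cite{Da}.

Section \ref{prelim} collects the results that we quote. Section \ref{chains}
introduces homology with well-ordered chains. In section \ref{alexander} we show
that the dichotomy yields coverings with little torsion. Sections \ref{cutting}
and \ref{books} prepare the dichotomy for cusped manifolds, and section
\ref{proofcusped} proves Theorem \ref{cusped}. Section \ref{proofclosed} proves
Theorem \ref{closed} and depends only on sections \ref{prelim}--\ref{alexander}.

\section{Preliminaries}\label{prelim}

\subsection{}\label{special}

Throughout, $\bG$ is an infinite word-hyperbolic group which acts properly and
cocompactly on a CAT(0) cube complex $\cX$, and $G$ is a normal subgroup of finite
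index. We call $G$ \emph{sufficiently small} if it lies in a suitable fixed
subgroup of finite index. By \cite{Ag2} and \cite{HW}, quasiconvex subgroups of
$\bG$ are separable, and for sufficiently small $G$ the complex $G\bs\cX$ is
special. We always take $G$ so small that it has the following two properties
\cite{HW}. First, it embeds in a right-angled Artin group, and hence has a
bi-invariant order \cite{DT}. Second, it embeds in a right-angled Coxeter group
$\Xi$ in such a way that $\cX$ is a $G$-invariant convex subcomplex of the Davis
complex of $\Xi$.

\begin{lem}\label{torsionfree}
Let $H\subset\bG$ be a quasiconvex subgroup which is isomorphic to the
fundamental group of a compact aspherical 3-manifold. Then $HG$ is torsion free
for all sufficiently small $G$.
\end{lem}
\begin{proof}
All subgroups of finite index in $H$ are separable in $\bG$. So the closure of
$H$ in the profinite completion of $\bG$ is the profinite completion
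$\widehat H$. The group $H$ is good in the sense of Serre \cite{AFW} and has
finite cohomological dimension. Hence $\widehat H$ is torsion free. The
nontrivial torsion elements of $\bG$ form finitely many conjugacy classes. Their
conjugates in the completion form a compact set disjoint from $\widehat H$, and
therefore disjoint from $\widehat HU$ for some open normal subgroup $U$.
\end{proof}

\subsection{}

Fix a bi-invariant order on $G$ and a prime field $\F$. For a subgroup
$H\subset G$ let $\cK_H$ be the Malcev--Neumann skew field of all series
$\sum_{h\in H}a_hh$, $a_h\in\F$, with well-ordered support. Put $\cK=\cK_G$. The
skew subfield $\cD\subset\cK$ generated by $\F G$ is the Hughes-free skew field
of $\F G$. It has the following properties.

\begin{theo}\label{fields}
\leavevmode
\begin{enumerate}
\item[1)] Every automorphism of $G$ extends uniquely to $\cD$.
\item[2)] If $G\subset\Lambda\subset\bG$ and $\Lambda$ is torsion free, then the
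crossed product $\cD*(\Lambda/G)$ is a skew field.
\item[3)] Let $G_0'\supset G_1'\supset\cdots$ be normal subgroups of $G$ with
trivial intersection and poly-$\Z$ quotients. Then the rank over $\cD$ of a matrix
over $\F G$ equals its rank over the Ore field of $\F[G/G_i']$ for all large $i$.
\end{enumerate}
\end{theo}

Part 1) follows from the uniqueness theorem of Hughes \cite{Hu}. Part 2) follows
from it and from the theorem of Fisher and S\'anchez-Peralta that $\F\Lambda$
embeds in a Linnell skew field \cite[Theorem 1.3]{FS}. Part 3) is due to
Jaikin-Zapirain \cite[Theorem 1.2]{Ja}.

\subsection{}\label{le}

Let $R=\Z[z_1^{\pm1},\dots,z_k^{\pm1}]$ and let $C_*$ be a complex of finitely
generated free $R$-modules. Let $\Delta\in R$ be the order of the torsion submodule
of $H_1(C_*)$. By \cite[Theorem 4]{Le1}, the upper growth rate of the torsion of
$H_1(C_*\otimes_R\Z[(\Z/m)^k])$, normalized by $m^k$, is at most the logarithmic
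Mahler measure of $\Delta$. In particular, if $\Delta$ is a unit, then the logarithm
of the order of this torsion is $o(m^k)$ as $m\to\infty$.

\subsection{}\label{kleinian}

Let $\Gamma\subset\PSL(2,\C)$ be a torsion free nonuniform lattice. Denote the
limit set of a subgroup $H$ by $L(H)$. If $H$ and $H'$ are convex cocompact, then
so is $H\cap H'$, and $L(H\cap H')=L(H)\cap L(H')$ \cite{SS}. By a theorem of
Thurston, finitely generated subgroups of such an $H$ are convex cocompact. By a
\emph{surface subgroup} we always mean a convex cocompact subgroup which is the
fundamental group of a closed orientable surface. Its limit set is a circle which
bounds two invariant open discs. We need three further facts.

\begin{enumerate}
\item[a)] Finitely generated subgroups of $\Gamma$, and of surface groups, are
separable \cite{AFW}, \cite{Sc}. So a compact subset of the corresponding
covering space embeds in a finite covering.
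\item[b)] Any two disjoint closed round discs in $S^2$ are separated by the limit
set of a surface subgroup \cite[Theorem 1.1]{CF}.
\item[c)] Let $C,C'$ be surface subgroups and $D=C\cap C'$. There is a finite subset
of $(C\cup C')\setminus D$ with the following property. Any subgroups of finite
index $C_1\subset C$ and $C_1'\subset C'$ which contain $D$ and avoid this subset
generate a convex cocompact group, naturally isomorphic to $C_1*_DC_1'$. This is
the combination theorem of Gitik \cite{Gi} and Baker and Cooper \cite{BC}; for
this form see \cite[Theorem 1.1]{Ya}.
\end{enumerate}

\subsection{}\label{filling}

Let $\Gamma$ be a relatively hyperbolic group. In each peripheral subgroup choose
a decreasing sequence of normal subgroups of finite index with trivial
intersection. Let $K_n$ be the normal closure in $\Gamma$ of the $n$-th terms.
Then $\bigcap_nK_n=1$, and $\Gamma/K_n$ is word-hyperbolic for large $n$ \cite{Os}.
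If $\Gamma$ is as in \ref{kleinian} and the peripheral subgroups are the cusp
groups, then a given convex cocompact subgroup maps isomorphically onto a
quasiconvex subgroup of $\Gamma/K_n$ for all large $n$ \cite[\S4]{AGM}.

\subsection{}\label{rank}

A compact orientable aspherical 3-manifold with empty or toral boundary has
finite coverings for which the number of generators of the fundamental group,
divided by the degree, is arbitrarily small. For closed graph manifolds see
\cite[Corollary 1.4]{FFL}. All other such manifolds are virtually fibered
\cite{AFW}, and one takes cyclic coverings along a fibration.

\section{Well-ordered chains}\label{chains}

Let a subgroup $H\subset G$ act freely on a cell complex $Z$ with finitely many
orbits of cells. We call a possibly infinite chain $\sum a_\sigma\sigma$,
$a_\sigma\in\F$, \emph{well-ordered} if $\{h\in H\colon a_{h\sigma}\neq0\}$ is
well-ordered for every cell $\sigma$. These chains form the complex
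$\cK_H\otimes_{\F H}C_*(Z;\F)$. We denote its homology by $\cH_*(Z)$.

This is the homology of $H\bs Z$ with local coefficients in $\cK_H$. So it is
invariant under equivariant homotopy, it has Mayer--Vietoris sequences, and its
Euler characteristic is $\chi(H\bs Z)$. Passing to a subgroup of finite index in
$H$ does not change the chains, and multiplies dimensions by the index. Note that
\emph{any part of a well-ordered chain is well-ordered}.

Let $Z$ be connected and $H\neq1$. Then $\cH_0(Z)=0$, because $1-h$ is invertible
for $h\neq1$. If $Z$ is an $n$-manifold, then also $\cH_n(Z,\partial Z)=0$, because
a nonzero relative cycle has full support. In particular, a line is acyclic. If
$H\bs Z$ is a compact surface, then
\begin{equation}\label{surfacedim}
\dim_{\cK_H}\cH_1(Z)=-\chi(H\bs Z).
\end{equation}

\begin{lem}\label{components}
Let $Z_a$ be the components of $Z$ and $H_a$ their stabilizers. Let
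$U_a\subset\cH_q(Z_a)$ be an $H$-invariant family of $\cK_{H_a}$-subspaces. A class in
$\cH_q(Z)$ lies in the $\cK_H$-span of the $U_a$ if and only if its restriction to
each $Z_a$ lies in $U_a$.
\end{lem}
\begin{proof}
We may assume that $Z=HZ_a$. The cycles with class in $U_a$ form a subspace of the
chain group $\cK_{H_a}^m$. It is the kernel of right multiplication by some matrix
over $\cK_{H_a}$. Its $\cK_H$-span is the kernel of the same matrix on $\cK_H^m$. This
matrix acts separately on the parts of a series which lie in the various cosets
$hH_a$.
\end{proof}

Now let $G\subset\Lambda\subset\bG$, let $H=G$, and suppose that the action on $Z$
extends to $\Lambda$. By Theorem \ref{fields}, 1), the group $\Lambda$ acts
semilinearly on $H_q(\cD\otimes_{\F G}C_*(Z;\F))$. Extension of scalars to $\cK$
turns this space into $\cH_q(Z)$. We call a subspace of $\cH_q(Z)$
\emph{$\Lambda$-rational} if it is spanned by a $\Lambda$-invariant
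$\cD$-subspace. Kernels of maps induced by $\Lambda$-equivariant maps are
$\Lambda$-rational, and so are intersections of $\Lambda$-rational subspaces.
Theorem \ref{fields}, 2), gives
\begin{equation}\label{divides}
[\Lambda:G]\ \text{ divides }\ \dim_\cK U,\quad
\text{if $U$ is $\Lambda$-rational and $\Lambda$ is torsion free.}
\end{equation}

Let $X$ be a connected triangulated 3-manifold on which $\bG$ acts properly,
cocompactly and simplicially. Put $X_G=G\bs X$. A \emph{plane} is a subcomplex
$\Pi\cong\R^2$ whose stabilizer is quasiconvex in $\bG$ and acts cocompactly on
$\Pi$. We put
\[
W(\Pi)=\ker\bigl(\cH_1(\Pi)\to\cH_1(X)\bigr).
\]
Let $Z$ be the disjoint union of a $\Lambda$-invariant family of planes with
finitely many orbits. Let $W(Z)\subset\cH_1(Z)$ be the span of the spaces $W(\Pi)$.
It maps to zero in $\cH_1(X)$. By Lemma \ref{components}, it consists of the classes
whose restriction to each single plane maps to zero.

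\begin{lem}\label{stable}
\leavevmode
\begin{enumerate}
\item[1)] Let $G'\subset G$ be a sufficiently small normal subgroup of finite index
in $\bG$. If a class in $\cH_1(Z)$ is supported on one $G'$-orbit of planes and maps
to zero in $\cH_1(X)$, then it lies in $W(Z)$.
\item[2)] The space $W(Z)$ is $\Lambda$-rational.
\end{enumerate}
\end{lem}
\begin{proof}
Let $H$ be the stabilizer of a plane $\Pi$ in $G$. By separability, $H$ is the
intersection of a decreasing sequence of subgroups $H_j$ of finite index in $G$. A
basis of $\cH_1(\Pi)$ identifies $\cH_1(H_j\Pi)$ with $\cK_{H_j}^m$. Let $R_j$ be the
kernel of the map from this space to $\cH_1(X)$. Then
$R_{j+1}=R_j\cap\cK_{H_{j+1}}^m$. The reduced echelon basis of $R_{j+1}$ remains
independent over $\cK_{H_j}$, so $\dim R_j$ does not increase. Once it is constant,
all $R_j$ have the same reduced echelon basis. Its entries lie in
$\bigcap_j\cK_{H_j}=\cK_H$. So $R_j$ is spanned by $W(\Pi)$ for large $j$.

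Any $G'\subset H_j$ therefore has the required property for the orbit of $\Pi$.
Being normal, it also has it for the orbits of the planes $g\Pi$, $g\in G$. There
are finitely many $G$-orbits, and 1) follows. By 1), $W(Z)$ is the kernel of the
map induced by the $\Lambda$-equivariant map $Z\to X\times(G'\bs\pi_0Z)$. This
proves 2).
\end{proof}

Taking $\Lambda=\bG$ in 2), we see that each of the properties $W(\Pi)=0$ and
$W(\Pi)=\cH_1(\Pi)$ depends only on the $\bG$-orbit of $\Pi$.

\section{Coverings with trivial Alexander polynomial}\label{alexander}

Let $\bG$, $\cX$, $G$ and $X$ be as above. Let $\cF$ be a $\bG$-invariant family of
planes in $X$ with finitely many orbits. We make the following assumptions.

\begin{enumerate}
\item[(A1)] There is an invariant decomposition $X=Y\cup T$, where $Y$ is a connected
3-manifold with nonempty boundary and $Y_G=G\bs Y$ is orientable. The set $T$
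consists of disjoint compact \emph{caps}, one attached to each component of
$\partial Y$. Either all caps are collars of tori, or all are twisted $I$-bundles over
closed orientable surfaces.
\item[(A2)] Each plane of $\cF$ lies in the interior of $Y$ and covers an embedded
two-sided surface in $X_G$. The planes of $\cF$ are the preimages of the hyperplanes
under an equivariant map $X\to\cX$ which is transverse to the hyperplanes.
\item[(A3)] Consider the lifts of the planes of $\cF$ to the universal covering of $Y$.
Join two of them if their stabilizers in $\pi_1(Y_G)$ intersect nontrivially. The
resulting graph is connected.
\item[(A4)] For each prime field $\F$, either $W(\Pi)=0$ for all $\Pi\in\cF$, or
$W(\Pi)=\cH_1(\Pi)$ for all $\Pi\in\cF$.
\end{enumerate}

These assumptions persist when $G$ is made smaller.

\begin{prop}\label{criterion}
Assume {\rm(A1)--(A4)}. For every $\varepsilon>0$ there is a normal subgroup $G^*$ of
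finite index in $\bG$ such that $G^*\subset G$ and
\[
\log t(X_{G^*})\le\varepsilon\,[\bG:G^*].
\]
\end{prop}

The proof needs two lemmas. Let $\nu>0$ be the number of caps in $X_G$.

\begin{lem}\label{betti}
For every prime field $\F$ we have $\dim_\cK\cH_1(X)=\nu$. For $\F=\Q$ we have
$W(\Pi)=0$ for all $\Pi\in\cF$.
\end{lem}
\begin{proof}
Let $S$ run over the surfaces in $Y_G$ covered by planes of $\cF$. Let $V$ be a
$G$-module on which $g-1$ is injective for all $g\neq1$. We claim that the
restriction map
\begin{equation}\label{restriction}
H^1(Y_G;V)\longrightarrow\bigoplus_SH^1(S;V)
\end{equation}
is injective. A class in the kernel defines an affine action of $\pi_1(Y_G)$ on $V$
in which the stabilizer of each lifted plane has a fixed point. These stabilizers
inject into $G$, so each of their nontrivial elements has only one fixed point. By
(A3) all the fixed points coincide. The common point is fixed by $\pi_1(Y_G)$, and
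the class is zero. This proves the claim. Taking $V=\cK$ and dualizing, we see that
the images of the spaces $\cH_1(\Pi)$ span $\cH_1(Y)$.

We have $\chi(X_G)=0$ and $\cH_0(X)=\cH_3(X)=0$. Hence $\dim\cH_1(X)=\dim\cH_2(X)$. The
caps are compact, so $G$ permutes them freely and $\dim\cH_2(T)=\nu$. As
$\cH_3(Y,\partial Y)=0$, there is an exact sequence
\begin{equation}\label{caps}
0\to\cH_2(T)\to\cH_2(X)\to\cH_2(Y,\partial Y).
\end{equation}
Thus $\dim\cH_1(X)\ge\nu$.

Suppose that $W(\Pi)=\cH_1(\Pi)$ for all $\Pi$. Then $\cH_1(Y)\to\cH_1(X)$ is zero, and
$\cH_1(X)$ injects into $\cH_1(X,Y)=\cH_1(T,\partial Y)$. This space has dimension $\nu$
if the caps are twisted and $\F=\F_2$, and it vanishes otherwise. So this case occurs
only for $\F=\F_2$, and then $\dim\cH_1(X)=\nu$.

Suppose that $W(\Pi)=0$ for all $\Pi$. Let $z$ be a well-ordered 2-cycle in $X$. Let
$u\in H^1(Y_G;\cK)$ be Poincar\'e dual to its image in $\cH_2(Y,\partial Y)$. Each plane
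$\Pi$ separates $X$ by (A2). The intersection of $z$ with $\Pi$ is the boundary of the
part of $z$ on one side of $\Pi$, so its class lies in $W(\Pi)=0$. By Lemma
\ref{components}, $u$ restricts to zero on every $S$. By \eqref{restriction} we get
$u=0$. So the last map in \eqref{caps} vanishes, and again $\dim\cH_1(X)=\nu$.
\end{proof}

By Lemmas \ref{stable} and \ref{betti} we may shrink $G$ so that
\begin{equation}\label{injective}
\cH_1(G\Pi)\to\cH_1(X)\quad\text{is injective for $\F=\Q$ and all $\Pi\in\cF$.}
\end{equation}
Put $G_0=G$. Given $G_i$, let $E_i$ be the set of $G_i$-orbits in $\cF$. Each $e\in E_i$
gives a two-sided surface $S_e\subset X_{G_i}$. Since the planes separate $X$, the
intersection number with $S_e$ defines a homomorphism $G_i\to\Z$. Together these form
$\psi_i\colon G_i\to\Z^{E_i}$. Put
\[
G_i'=\ker\psi_i,\qquad A_i=G_i/G_i',\qquad G_{i+1}=\psi_i^{-1}(2\Z^{E_i}).
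\]
The groups $G_i$ and $G_i'$ are normal in $\bG$. We have
$G_{i+1}'\subset G_i'\subset G_{i+1}$. Therefore $G_i'/G_{i+1}'\subset A_{i+1}$ is free
abelian, and all $G/G_i'$ are poly-$\Z$. The next lemma adapts the proof of
\cite[Theorem 2.2]{Ag1}.

\begin{lem}\label{residual}
We have $\bigcap_iG_i=1$.
\end{lem}
\begin{proof}
Let $\Xi_0=\Xi$ be the Coxeter group of \ref{special}. Given the reflection subgroup
$\Xi_i$, double its fundamental chamber along a bounding wall which is nearest to the
base vertex. The doubled chamber belongs to a right-angled reflection subgroup
$\Xi_{i+1}$ of index two. The chambers exhaust the Davis complex, so
$\bigcap_i\Xi_i=1$. The homomorphism $\Xi_i\to\Z/2$ with kernel $\Xi_{i+1}$ counts the
crossings with one $\Xi_i$-orbit of walls. If $G_i\subset\Xi_i$, then by (A2) its
restriction to $G_i$ is a sum of components of $\psi_i$, reduced modulo $2$. Hence
$G_{i+1}\subset\Xi_{i+1}$.
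\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Let $\F(A_i)$ be the field of fractions of $\F[A_i]$, and put
\[
\beta_i(\F)=\frac{\dim H_1(X_{G_i};\F(A_i))}{[G:G_i]}.
\]
The Ore field of $\F[G/G_i']$ is $\F(A_i)\otimes_{\F[A_i]}\F[G/G_i']$. So $\beta_i(\F)$ is the
first Betti number of $X_G$ over this Ore field. By Theorem \ref{fields}, 3), and Lemmas
\ref{betti} and \ref{residual}, it equals $\nu$ for large $i$.

We need one index $i$ for all fields. The number $\beta_i(\F)$ can also be computed on
$X_{G_{i+1}}$, using the quotient $\F[G_{i+1}/G_i']$ of the commutative ring $\F[A_{i+1}]$.
Ranks can only drop under specialization, so $\beta_{i+1}(\F)\le\beta_i(\F)$. For fixed $i$ we
have $\beta_i(\F_p)=\beta_i(\Q)$ for all but finitely many $p$. It follows that for all large $i$,
\begin{equation}\label{allprimes}
\beta_i(\F_p)=\beta_i(\Q)=\nu\quad\text{for every prime $p$.}
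\end{equation}
By the long exact sequence, the dimension of the kernel in \eqref{injective} is determined
by the Betti numbers of $G\Pi$, of $X$, and of the pair. We apply Theorem \ref{fields}, 3),
to these. For large $i$ and all $e\in E_i$ we find that
\begin{equation}\label{injective2}
H_1(S_e;\Q(A_i))\to H_1(X_{G_i};\Q(A_i))\quad\text{is injective.}
\end{equation}

Fix such an $i$. Let $R=\Z[z_e^{\pm1}\colon e\in E_i]$, regarded as a local system on $X_{G_i}$
via $\psi_i$. Let $\Delta$ be the order of the torsion submodule of $H_1(X_{G_i};R)$. We show
that $\Delta$ is a unit.

Fix $e$. Let $k$ be the field of rational functions over $\Q$ in the variables other than
$z=z_e$. Then $H_1(X_{G_i};k[z^{\pm1}])$ is the homology, with local coefficients in $k$, of
the infinite cyclic covering dual to $S_e$. A lift of $S_e$ divides this covering into a
positive and a negative half. We argue as in \cite{Mi}. A torsion class $x$ is annihilated
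by a polynomial with nonzero constant term. So for every $m$ it is a combination of the
$z^jx$ with $j\ge m$, and also of those with $j\le-m$. Hence $x$ is carried by each of the
two halves. By the Mayer--Vietoris sequence it comes from $H_1(S_e;k)$. As $x$ vanishes
over $k(z)$, \eqref{injective2} gives $x=0$. Thus no irreducible factor of $\Delta$ involves
$z_e$.

So $\Delta$ is an integer, up to a unit. By \eqref{allprimes}, the second boundary map of
$X_{G_i}$ has the same rank over $R/pR$ as over $R$. Hence its cokernel is free over the
discrete valuation ring $R_{(p)}$, and $p$ does not divide $\Delta$. Therefore $\Delta$ is a
unit.

Let $G^*=\psi_i^{-1}(m\Z^{E_i})$. This group is normal in $\bG$. The
$(\Z/m)^{E_i}$-covering of $X_{G_i}$ is a disjoint union of copies of $X_{G^*}$. By
\ref{le} we get $\log t(X_{G^*})=o([G_i:G^*])$ as $m\to\infty$.
\end{proof}

\section{Cutting cycles along geodesics}\label{cutting}

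Let a subgroup $C\subset G$ act freely and cocompactly on $\bH^2$ by orientation preserving
isometries. Let $\ell$ be a lift of a closed geodesic. We say that a subspace
$W\subset\cH_1(\bH^2)$ \emph{splits along} $\ell$ if every class in $W$ is a sum of two classes in
$W$ which are carried by the two closed half-planes bounded by $\ell$. There is at most one
way to write a class as a sum of classes carried by the two half-planes. Indeed, a bounding
2-chain can be cut along $\ell$, and $\ell$ carries no nonzero well-ordered 1-cycle.

\begin{prop}\label{dichotomy}
Let $\cL$ be the set of all lifts of finitely many closed geodesics in $C\bs\bH^2$. Assume
that $\cL$ cuts $\bH^2$ into compact polygons. If a $\cK_C$-subspace $W\subset\cH_1(\bH^2)$ splits
along every $\ell\in\cL$, then $W=0$ or $W=\cH_1(\bH^2)$.
\end{prop}
\begin{proof}
We use the cell structure defined by $\cL$. Its 1-skeleton is connected, so any two lines
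of $\cL$ are joined by a chain of crossing lines. Let $\alpha_\ell>1$ generate the stabilizer
of $\ell$, and orient $\ell$ in the direction of $\alpha_\ell$. These orientations are
$C$-invariant, because the order is bi-invariant. Positive rays are well-ordered chains.
The sequence $\alpha_\ell^{-n}$ is decreasing. So a well-ordered chain vanishes on all cells
which touch $\ell$ near its negative end.

Every 1-cycle is the boundary of an infinite 2-chain $h$, not necessarily well-ordered. We
regard $h$ as a function on the polygons. Let $\cW$ be the $\F$-vector space of all $h$ such
that $\partial h$ is well-ordered and has its class in $W$. It is $C$-invariant and contains the
constants. Each $h\in\cW$ has a constant value $h(\ell)$ on the polygons which touch $\ell$ near
its negative end. For a half-plane $U$ bounded by $\ell$, put
\[
m_Uh=\begin{cases}h&\text{on }U,\\ h(\ell)&\text{outside }U.\end{cases}
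\]
Then $\partial m_Uh$ and $\partial(h-m_Uh)$ are well-ordered cycles, carried by the two
half-planes. Hence $m_Uh\in\cW$.

Let $\ell$ and $\ell'$ cross. Let $q_{\ell\ell'}$ be the characteristic function of the quadrant
between their positive rays. Let $U$ be the side of $\ell$ containing the negative end of
$\ell'$, and $U'$ the side of $\ell'$ containing the negative end of $\ell$. Comparing values on
the four quadrants gives
\begin{equation}\label{commutator}
m_{U'}m_Uh-m_Um_{U'}h=\bigl(h(\ell')-h(\ell)\bigr)\,q_{\ell\ell'}.
\end{equation}

Assume first that no $q_{\ell\ell'}$ lies in $\cW$, and let $h\in\cW$. By \eqref{commutator} all the
values $h(\ell)$ agree, and we may take them to be zero. Let $\sigma$ be a polygon with an edge
on $\ell$. The set
\[
E=\{g\in C\colon h(g\sigma)\neq h(g\alpha_\ell^{-1}\sigma)\}
\]
is well-ordered, because $\partial h$ is. For each $g$ we have $h(g\alpha_\ell^{-n}\sigma)=0$ for large
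$n$. So the support of $g\mapsto h(g\sigma)$ lies in $E\cdot\{\alpha_\ell^n\colon n\ge0\}$. A product of two
well-ordered sets is well-ordered. Hence $h$ is a well-ordered chain, and $W=0$.

Now assume that $q=q_{\ell\ell'}\in\cW$, and let $\ell''$ be any line of $\cL$ crossing $\ell$. Translate
$\ell'$ by a large negative power of $\alpha_\ell$. Then $\ell''$ misses $\ell'$, and exactly one end of
$\ell''$ lies in the quadrant. If it is the negative end, then $q(\ell'')=1$ and $q(\ell)=0$. So
$q_{\ell\ell''}\in\cW$ by \eqref{commutator}. If it is the positive end, then $q(\ell'')=0$. So
$q_{\ell\ell''}=m_Uq\in\cW$, where $U$ is the side of $\ell''$ which does not contain $\ell'$. By
connectedness, $\cW$ contains the functions $q_{\ell\ell'}$ of all crossing pairs.

Their boundaries span all well-ordered 1-cycles. To see this, note that the lines are
acyclic. So the 1-chains correspond bijectively to the 0-chains on the disjoint union of the
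lines. Under this correspondence the cycles are spanned by the differences of two copies of
a vertex, and such a difference corresponds to $\pm\partial q_{\ell\ell'}$. Hence $W=\cH_1(\bH^2)$.
\end{proof}

\section{Books of $I$-bundles}\label{books}

In this section and the next, $\Gamma$ is as in \ref{kleinian}. We truncate the cusps and write
$M$ for the resulting compact manifold. Let $K_n$ be the subgroup generated by the $n!$-th
powers of all parabolic elements. Every subgroup of finite index contains $K_n$ for large $n$.

Let $P_1,P_2,P_3$ be compact orientable surfaces, not necessarily connected and without disc
components, glued along a common nonempty boundary. By a \emph{book} we mean an orientable
thickening $N$ of $P_1\cup P_2\cup P_3$ with
\[
\partial N=S_{12}\sqcup S_{23}\sqcup S_{31},
\]
where $S_{ij}$ is a parallel copy of $P_i\cup P_j$. The components of the $P_i$ are the
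\emph{pages}, and their boundary curves are the \emph{bindings}. A \emph{book over $M$} is a connected
book which is embedded in the interior of a finite covering $M'$ of $M$, and whose fundamental
group injects onto a convex cocompact subgroup of $\Gamma$.

\begin{lem}\label{limitset}
In \ref{kleinian}, c), the subgroups can be chosen so that the limit set of $C_1*_DC_1'$ avoids
a given compact subset of $S^2\setminus(L(C)\cup L(C'))$.
\end{lem}
\begin{proof}
Choose decreasing sequences $C_j$ and $C_j'$ of such subgroups, each with intersection $D$. Put
$H_j=C_j*_DC_j'$. Consider the Cayley graph of $H_1$ for generators in $C_1\cup C_1'$. The set
$Z_j=H_jC_1\cup H_jC_1'$ is the union of the vertex cosets over a subtree of the Bass--Serre tree
of $H_1$. A geodesic which leaves $Z_j$ does so through a coset of $D$, and it can only return
through the same coset. Since $D$ is quasiconvex, the $Z_j$ are uniformly quasiconvex. The
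subtrees decrease to a single edge, so $\bigcap_jZ_j=C_1\cup C_1'$. A geodesic ray from $1$ to a
point of $\bigcap_jL(H_j)$ stays uniformly close to every $Z_j$, and hence to $C_1\cup C_1'$. So the
compact sets $L(H_j)$ decrease to $L(C)\cup L(C')$.
\end{proof}

\begin{prop}\label{existence}
Let $C$ be a surface subgroup and let $\xi\neq\eta$ be points of $L(C)$. There is a book over $M$
with the following properties. The surface $S_{12}$ is connected, its fundamental group has finite
index in $C$, and the endpoints of some lift of a binding to its universal covering separate
$\xi$ from $\eta$ in $L(C)$.
\end{prop}
\begin{proof}
Let $U$ and $U^-$ be the discs bounded by $L(C)$. We first find a surface subgroup whose limit set
touches $L(C)$ from one side.

Choose a surface subgroup $C'$ whose limit set separates $\xi$ from $\eta$. Let $U'$ be its disc
containing $\xi$, and put $D=C\cap C'$. The component $J$ of $L(C)\setminus L(D)$ containing $\xi$ is an
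arc in $U'$. It is invariant under some $\alpha\in D\setminus\{1\}$, which fixes its endpoints. As
$\langle\alpha\rangle\bs J$ is compact, we can push $J$ to an $\alpha$-invariant arc in $U\cap U'$. By Lemma
\ref{limitset}, this arc avoids the limit set of a suitable amalgam. Let $\Omega\subset U\cap U'$ be the
component of the domain of discontinuity of the amalgam which contains the arc. Let $B$ be its
stabilizer in the amalgam.

The limit set of the amalgam is the closure of a connected union of circles. So $\Omega$ is simply
connected. Also $B\bs\Omega$ is compact. Hence $B$ is a surface subgroup and $\Omega$ is one of its two
discs. Put $D_1=B\cap C$. Then $\alpha\in D_1$, and $\eta\notin L(D_1)$ because $L(B)\subset\overline{U'}$. The
component of $L(C)\setminus L(D_1)$ containing $\eta$ is disjoint from $J$. So its endpoints separate $\xi$
from $\eta$.

Now apply \ref{kleinian}, c), to $C$ and $B$. We obtain a convex cocompact group $H=C_1*_{D_1}B_1$. By
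separability we may assume that the convex core of $D_1$ embeds in each of the two closed
hyperbolic surfaces with groups $C_1$ and $B_1$. Then $D_1$ is malnormal in both factors. Attach to
each vertex of the Bass--Serre tree the limit circle of its stabilizer. The circles of two distinct
vertices meet exactly when the vertices are adjacent. The neighbours of $L(C)$ lie in $\overline U$. Every
other circle is joined to one of these by a chain of circles which miss $L(C)$, and so lies in $U$.
Hence $L(H)$ misses $U^-$. For the same reason it misses $\Omega$.

It follows that $S=C_1\bs U^-$ and $S'=B_1\bs\Omega$ are two boundary components of the compact Kleinian
manifold of $H$. This manifold has incompressible boundary, since $L(H)$ is connected. Let $Q\subset S$
be the essential subsurface with fundamental group $D_1=C_1\cap B_1$. It is homotopic into $S'$. By the
characteristic submanifold theorem \cite{JS}, the homotopy can be realized by an embedded product
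$Q\times I$ joining $S$ to $S'$. A regular neighbourhood $N$ of $S\cup(Q\times I)\cup S'$ is a book. Here $P_1=Q$,
and $P_2$ and $P_3$ are the complements of $Q$ in $S$ and $S'$. Its fundamental group is $H$. By separability
it embeds in a finite covering of $M$. The endpoints found above are those of a lift of a component
of $\partial Q$.
\end{proof}

\begin{prop}\label{splitting}
Let $N\subset M'$ be a book over $M$, with fundamental group $H$. There is a subgroup
$\Gamma_N\subset\pi_1(M')$ of finite index with the following property. Let $K_n\subset\Gamma_N$ and $\bG=\Gamma/K_n$,
and let $X$ be the covering of $M$ with group $K_n$. Assume that $\bG$ and $G\subset\Gamma_N/K_n$ are as in
\ref{special}, that $H$ injects onto a quasiconvex subgroup of $\bG$, and that $HG$ is torsion free.
Then, for every $\F$ and every plane $\Pi\subset X$ over $S_{12}$, the space $W(\Pi)$ splits along all lifts of
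bindings in $\Pi$.
\end{prop}
\begin{proof}
Let $V$ be the closure of $M'\setminus N$, and let $DV$ be its double along $\partial N$. The surface $\partial N$ is
incompressible. So the components of $V$ are $\pi_1$-injective, and those of $DV$ are aspherical with empty
or toral boundary. By \ref{rank} there is a covering $E\to DV$ of some degree $m$ such that the fundamental
groups of the components of $E$ have fewer than $m$ generators altogether. By separability we can choose
$\Gamma_N$ so that $E$ becomes trivial over both halves of $DV$ when it is pulled back to the covering of $V$
defined by $\Gamma_N$.

Put $\bG'=\pi_1(M')/K_n$ and $d=[\bG':G]$. A tilde will denote preimages in $X$, and all dimensions are over
$\cK$. The components of $\partial\widetilde N$ are planes. They separate $X$, because $H_1(X;\Z)$ is generated by
loops in $\partial X$. Put $W=W(\partial\widetilde N)$. Let $I$ and $I'$ be the subspaces of classes in $W$ which vanish
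in $\cH_1(\widetilde N)$ and in $\cH_1(\widetilde V)$, respectively.

We first show that
\begin{equation}\label{sum}
W=I+I'.
\end{equation}
The space $W$ is spanned by cycles $c=\partial z$ which lie on a single plane. Let $z_N$ be the part of $z$ in the
interior of $\widetilde N$. Then $c_N=\partial z_N$ is a cycle on $\partial\widetilde N$, and $c-c_N$ bounds in $\widetilde V$. Let $\Pi$ be any
component of $\partial\widetilde N$. Take the part of $z$ in the open side of $\Pi$ towards $\widetilde N$. Its boundary is
either $c_N|_\Pi$ or $c_N|_\Pi+c$. So the class of $c_N|_\Pi$ lies in $W(\Pi)$. By Lemma \ref{components} the class of
$c_N$ lies in $W$, and \eqref{sum} follows.

Next we show that
\begin{equation}\label{outside}
2\dim I'<\dim W+d.
\end{equation}
Let $V_G=G\bs\widetilde V$, and let $E_G$ be the pullback of $E$ to the double of $V_G$. It consists of $2m$ copies of
$V_G$, glued along $m$ copies of each component of $G\bs\partial\widetilde N$. Pull the local system $\cK$ back along the
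folding map $E_G\to V_G$. It is nontrivial on each component, so $H_0$ and $H_3$ vanish. Also $\chi(E_G)=0$, and
$E_G$ covers $E$ with degree $d$. Counting generators gives
\[
\dim H_2(E_G;\cK)=\dim H_1(E_G;\cK)<md.
\]
The space $W$ is the direct sum of its parts on the components of $G\bs\partial\widetilde N$. So adding the two classes on
each gluing surface defines a map $(I')^{2m}\to W^m$. For an element of its kernel, the bounding chains in the
pieces fit together to a 2-cycle of $E_G$. The homology class of this cycle determines the element. Therefore
$2m\dim I'-m\dim W<md$, which is \eqref{outside}.

From \eqref{sum} and \eqref{outside} we get $\dim W-2\dim I<d$. Both $W$ and $I$ are $\bG'$-rational by Lemma
\ref{stable}. Both are direct sums of their parts over the $G$-orbits of components of $\widetilde N$. The group $\bG'$
permutes these orbits transitively, with stabilizer $HG$. By \eqref{divides}, both dimensions are divisible by
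$[\bG':HG][HG:G]=d$. Hence
\begin{equation}\label{equality}
\dim W\le2\dim I.
\end{equation}

The lifted bindings are acyclic. So, with $B_i=\cH_1(\widetilde P_i)$, we have
\[
\cH_1(\widetilde N)=B_1\oplus B_2\oplus B_3,\qquad\cH_1(\widetilde S_{ij})=B_i\oplus B_j.
\]
Write $W=W_{12}\oplus W_{23}\oplus W_{31}$ with $W_{ij}=W(\widetilde S_{ij})$. Then $I$ is identified with the space of all
$(x_1,x_2,x_3)\in B_1\oplus B_2\oplus B_3$ such that $x_i-x_j\in W_{ij}$ for all three pairs. Put $I_k=I\cap B_k$. For
$\{i,j,k\}=\{1,2,3\}$ the map $I\to W_{ij}$, $x\mapsto x_i-x_j$, has kernel $I_k$. Therefore
\[
\dim W\ge3\dim I-\sum_k\dim I_k\ge2\dim I.
\]
By \eqref{equality} both inequalities are equalities. Hence $I=I_1\oplus I_2\oplus I_3$ and $W_{ij}=I_i\oplus I_j$.

The space $I_1=W_{12}\cap B_1=W_{31}\cap B_1$ is preserved by restriction to a plane over $S_{12}$, and by restriction to
a plane over $S_{31}$. The components of $\widetilde N$ are simply connected, so their pages and bindings form trees. Thus
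the two planes along a page over $P_1$ have no other page in common. It follows that $I_1$ is preserved by
restriction to a single page. The same holds for $I_2$, and hence for $W(\Pi)$. By Lemma \ref{components}, $W(\Pi)$ is
preserved by restriction to any union of pages. This includes the half-planes bounded by lifts of bindings.
\end{proof}

\section{Proof of Theorem \ref{cusped}}\label{proofcusped}

We begin by choosing surfaces. Every geodesic of $\bH^3$ has a translate which meets a fixed compact set. By
\ref{kleinian}, b), and compactness, there is a finite set $\cC$ of surface subgroups such that any two points of $S^2$
are separated by the limit set of a conjugate of a member of $\cC$.

Call two surface subgroups \emph{adjacent} if their intersection is nonabelian. Any two surface subgroups are
joined by a chain of adjacent ones. Indeed, by \ref{kleinian}, b), some third limit circle meets both of their limit
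circles. So we may assume that they intersect nontrivially. If the intersection is cyclic, form an amalgam as in
\ref{kleinian}, c), in which it is represented by a simple curve on both surfaces. Cut both surfaces along this
curve and reglue them crosswise. A component of the result is $\pi_1$-injective in the amalgam, and gives a surface
subgroup adjacent to both.

Fix $C_0\in\cC$. Add to $\cC$ chains which join $C_0$ to the other members and to $sC_0s^{-1}$, where $s$ runs over
generators of $\Gamma$. Then the adjacency graph on all conjugates of members of $\cC$ is connected.

For each $C\in\cC$ choose an embedded surface in $C\bs\bH^3$ which is a deformation retract. We arrange that the
images of these surfaces lie in the interior of $M$ and are in general position. Their lifts are walls in $\bH^3$. The
action of $\Gamma$ on the dual cube complex is the relative cubulation of Einstein and Groves \cite{EG}. It is
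cocompact, because pairwise intersecting walls all meet a ball of bounded radius. The fixed points of a loxodromic
element are separated by a wall, so such an element fixes no cube. Hence the stabilizers of edges are trivial, and
the nontrivial stabilizers of vertices are the cusp groups. For large $n$ the quotient $\cX$ of this complex by $K_n$
is CAT(0) \cite[Corollary 6.6]{GM}. The hyperbolic group $\bG=\Gamma/K_n$ acts on it properly and cocompactly.

Next we choose books. For $C\in\cC$ fix a Fuchsian action on $\bH^2$. By Proposition \ref{existence}, every geodesic
of $\bH^2$ crosses a lift of the geodesic representative of a binding of some book. By compactness, finitely many
books and their $C$-conjugates suffice. Finitely many conjugates of each book give a $C$-invariant family $\cL_C$
of geodesics. This family cuts $\bH^2$ into compact polygons. Otherwise some complementary region contains a
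ray, and a limit of translates of this ray is a geodesic which crosses no line of $\cL_C$. In this way we obtain a
finite list of books $N$, with groups $H$. It does not depend on $n$.

Let $\Gamma'\subset\Gamma$ be a subgroup of finite index and let $\varepsilon>0$. Choose a normal subgroup $\Gamma''$ of finite index in
$\Gamma$ which lies in $\Gamma'$ and in all the groups $\Gamma_N$, and such that all lifts of our surfaces to $\Gamma''\bs\bH^3$ are
embedded. Take $n$ so large that $\cX$ and $\bG$ are as above, that $K_n\subset\Gamma''$, and that all the groups $C$ and $H$ inject
onto quasiconvex subgroups of $\bG$; see \ref{filling}. By Lemma \ref{torsionfree} we can take $G\subset\Gamma''/K_n$ so small
that all the groups $HG$ are torsion free. Let $X$ be the covering of $M$ with group $K_n$. Its boundary consists of
tori, and we let $T$ be a collar of the boundary. Let $\cF$ be the family of all lifts of our surfaces to $X$. Then
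(A1), (A2) and (A3) hold by construction.

We verify (A4). Fix $\F$, and let $\Pi$ be the plane of $C\in\cC$. For each book chosen for $C$, the corresponding plane
over $S_{12}$ is homotopic to $\Pi$, equivariantly for a subgroup of finite index in $C$. By Proposition \ref{splitting},
$W(\Pi)$ splits along every line of $\cL_C$. By Proposition \ref{dichotomy}, it is $0$ or $\cH_1(\Pi)$. By the remark after
Lemma \ref{stable}, the same holds for all planes of $\cF$.

Let $\Pi$ and $\Pi'$ belong to adjacent subgroups. Their stabilizers in $G$ have a common free subgroup $F$ of rank
two. The first homology of the tree of $F$ has dimension one. It injects into $\cH_1(\Pi)$, because $F$ is carried by an
essential subsurface of a finite covering \cite{Sc} and the boundary lines are acyclic. Likewise it injects into
$\cH_1(\Pi')$, and the two maps to $\cH_1(X)$ agree. So $W(\Pi)=\cH_1(\Pi)$ implies $W(\Pi')\neq0$. Since the adjacency graph is
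connected, (A4) follows.

By Proposition \ref{criterion}, $\Gamma'$ contains a normal subgroup $\Gamma^*$ of finite index in $\Gamma$ with
$\log t(\Gamma^*\bs\bH^3)\le\varepsilon[\Gamma:\Gamma^*]$. Start with $\Gamma_0=\Gamma$. To obtain $\Gamma_j$, take $\varepsilon=1/j$, and let $\Gamma'$ be the
intersection of $\Gamma_{j-1}$ with all subgroups of index at most $j$. As $\Gamma$ is residually finite, this defines a tower,
and Theorem \ref{cusped} is proved. \qed

\section{Proof of Theorem \ref{closed}}\label{proofclosed}

Let $\cP\subset\bH^3$ be the compact triangular prism with ends $r,a$, sides $b,c,d$, and Coxeter diagram
\[
r\ \cdots\cdots\ a\ \overset{4}{\text{------}}\ b\ \overset{3}{\text{------}}\ c\ \overset{8}{\text{------}}\ d .
\]
Thus $r$ and $a$ are at some distance $\delta>0$, a label $k$ means the angle $\pi/k$, and all other pairs of faces are
orthogonal. The prism exists by Andreev's theorem. We denote the reflections by the same letters and let $\Gamma$ be
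the group they generate.

The Gram matrix of $a,b,c,d$ has leading principal minors $1$, $1/2$, $1/4$ and $-\sqrt2/8$. The full Gram matrix has
rank four, which gives $4\cosh^2\delta=4+2\sqrt2$. So the cyclic products of twice the Gram matrix are integers of
$\Q(\sqrt2)$, and the conjugate Gram matrix is positive semidefinite. By Vinberg's criterion \cite{Vi}, $\Gamma$ is
arithmetic.

The triangle group $P=\langle b,c,d\rangle$ acts on the plane of $r$. It is the symmetry group of the triangulation $\{3,8\}$,
in which eight triangles meet at each vertex. The translates of this plane are pairwise disjoint. So $\Gamma$ is
hyperbolic relative to $P\times\langle r\rangle$. Define a homomorphism $P\to\GL(2,\Z/8)/\{\pm1\}$ by
\[
b\mapsto\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
c\mapsto\begin{pmatrix}-1&1\\0&1\end{pmatrix},\qquad
d\mapsto\begin{pmatrix}-1&0\\0&1\end{pmatrix}.
\]
Its image contains $\SL(2,\Z/8)/\{\pm1\}$, and hence the central involution given by the scalar $3$. Let $P_1$ be the
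preimage of the group of scalars $\{1,3\}$. Let $w\colon P_1\to\Z/2$ be the resulting surjection. Then $P_1$ is normal in $P$
and $w$ is $P$-invariant. The group $P_1$ preserves orientation, since these scalars have determinant $1$. It is torsion
free, since no nontrivial power of $bc$, $cd$ or $bd$ maps to a scalar.

Put $P_{n+1}=[P_n,P_n]P_n^3$. Orientable surface groups are residually $3$-groups, so $\bigcap_nP_n=1$. The index of $P_n$
in $P_1$ is odd, so $P_n'=P_n\cap\ker w$ has index two in $P_n$. The groups
\[
\{g\,r^{w(g)}\colon g\in P_n\}
\]
are normal and of finite index in $P\times\langle r\rangle$, and they decrease to the trivial group. Let $K_n$ be their normal
closures in $\Gamma$. By \ref{filling} we have $\bigcap_nK_n=1$. For large $n$ put
\[
\bG=\Gamma/K_n,\qquad X=K_n\bs\bH^3.
\]

We describe these explicitly. The presentation of $A=\langle a,b,c,d\rangle$ shows that $A$ is the semidirect product of $P$
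with the right-angled Coxeter group whose nerve is $\{3,8\}$. The generators of the latter are the $P$-conjugates of
$a$. Passing from $\Gamma$ to $\bG$ kills $P_n'$ and identifies $r$ with the central involution $\iota$ of $P/P_n'$ which generates
$P_n/P_n'$. Hence
\[
\bG=A/\langle\!\langle P_n'\rangle\!\rangle=\Xi_n\rtimes(P/P_n'),
\]
where $\Xi_n$ is the right-angled Coxeter group with nerve $P_n'\bs\{3,8\}$. For large $n$ this nerve is a flag complex
without induced squares. So $\bG$ is hyperbolic, and it acts properly and cocompactly on the Davis complex $\cX$ of
$\Xi_n$ \cite{Da}. The finite subgroups of $\Gamma$ inject into $\bG$, so $X$ is a manifold.

The quotient $\langle\!\langle P_n'\rangle\!\rangle\bs A\cP$ is a connected orientable manifold. Its boundary components are copies of
$P_n'\bs\bH^2$. We obtain $X$ from it by gluing the face $r$ of each prism $\gamma\cP$ to that of $\gamma\iota\cP$. This folds each boundary
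component onto the closed orientable surface $P_n\bs\bH^2$, and turns its collar into a twisted $I$-bundle. Thus (A1)
holds for small $G$.

Let $\cF$ be the family of walls of the reflection group $\Xi_n$ acting on $X$. It is a single $\bG$-orbit. The wall $\Pi$ of $a$ is
a hyperbolic plane tiled by regular right-angled octagons. The full symmetry group $\langle bab,c,d\rangle$ of this tiling injects
into $\bG$. Its image contains, with finite index, the standard subgroup of $\Xi_n$ defined by the link of a vertex, and so
it is quasiconvex. The natural map $X\to\cX$ gives (A2) for small $G$. In $A\cP$, two crossing walls meet in the axis of a
loxodromic element which preserves both. The walls of one chamber cross according to the connected graph of
$\{3,8\}$, and adjacent chambers share a wall. This gives (A3).

We now verify (A4). Pair the sides of one octagon according to the word $xyzuxuzy$. The vertices fall into two
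cycles of length four. By Poincar\'e's polygon theorem, the side pairings generate a torsion free subgroup
$C\subset\langle bab,c,d\rangle$ with
\[
\chi(C\bs\Pi)=2-4+1=-1.
\]
By Lemma \ref{torsionfree}, $\Lambda=CG$ is torsion free for small $G$. Then $\Lambda$ acts freely on the union $Z=\Lambda\Pi$ of
disjoint planes. The closed surface $\Lambda\bs Z$ is covered by $C\bs\Pi$, so it also has Euler characteristic $-1$. By
\eqref{surfacedim},
\[
\dim_\cK\cH_1(Z)=[\Lambda:G].
\]
The subspace $W(Z)$ is $\Lambda$-rational by Lemma \ref{stable}. By \eqref{divides} it is $0$ or $\cH_1(Z)$. This holds for every
$\F$. Since $\cF$ is a single orbit, (A4) follows.

Enumerate the nontrivial elements $\gamma_1,\gamma_2,\dots$ of $\Gamma$ and put $\Gamma_0=\Gamma$. Suppose that $\Gamma_{j-1}$ is a normal subgroup of
finite index which contains $K_n$ for all large $n$. Choose such an $n$, large enough for the above, with $\gamma_j\notin K_n$. As
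$\bG$ is residually finite, we can take $G\subset\Gamma_{j-1}/K_n$ so small that it avoids the image of $\gamma_j$. Apply Proposition
\ref{criterion} with $\varepsilon=1/j$, and let $\Gamma_j$ be the preimage of $G^*$. We obtain a decreasing sequence of torsion free
normal subgroups with trivial intersection. The closed nonorientable manifolds $X_j=\Gamma_j\bs\bH^3$ satisfy
\begin{equation}\label{nonorientable}
\log t(X_j)=o(\vol(X_j)).
\end{equation}

Let $M_j$ be the orientation double covering of $X_j$, and put $M=M_1$. Then $M$ is closed and arithmetic, and $(M_j)$ is a
tower over $M$. Let $\Z^-$ be the orientation system of $X_j$. Multiplication by $2$ on $\Z[\Z/2]$ factors through $\Z\oplus\Z^-$.
So the kernel of
\[
H_1(M_j;\Z)\to H_1(X_j;\Z)\oplus H_1(X_j;\Z^-)
\]
is annihilated by $2$. By Poincar\'e duality, $H_1(X_j;\Z^-)\cong H^2(X_j;\Z)$, whose torsion subgroup has order $t(X_j)$.
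Hence
\[
t(M_j)\le t(X_j)^2\,2^{\,b_1(M_j;\F_2)}.
\]
The transfer sequence and the universal coefficient theorem give
\[
b_1(M_j;\F_2)\le2b_1(X_j;\F_2)\le2b_1(X_j;\Q)+2\log_2t(X_j).
\]
Therefore
\[
\log t(M_j)\le4\log t(X_j)+b_1(X_j;\Q)\log4 .
\]
The $L^2$-Betti numbers of a closed hyperbolic 3-manifold vanish. So $b_1(X_j;\Q)=o(\vol(X_j))$ by L\"uck's approximation
theorem \cite{Lu1}. Together with \eqref{nonorientable} this gives \eqref{zero}, and Theorem \ref{closed} is proved. \qed

\begin{thebibliography}{MMM}
\bibitem[Ag1]{Ag1} I. Agol, {\it Criteria for virtual fibering}, J. Topol. {\bf 1} (2008), 269--284.
\bibitem[Ag2]{Ag2} I. Agol, {\it The virtual Haken conjecture}, Doc. Math. {\bf 18} (2013), 1045--1087.
\bibitem[AGM]{AGM} I. Agol, D. Groves, J.F. Manning, {\it Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. {\bf 13} (2009), 1043--1073.
\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, {\it 3-manifold groups}, European Math. Soc., Z\"urich, 2015.
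\bibitem[AOS]{AOS} G. Avramidi, B. Okun, K. Schreve, {\it Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. {\bf 226} (2021), 711--723.
\bibitem[BC]{BC} M. Baker, D. Cooper, {\it A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. {\bf 1} (2008), 603--642.
\bibitem[BSV]{BSV} N. Bergeron, M.H. \c{S}eng\"un, A. Venkatesh, {\it Torsion homology growth and cycle complexity of arithmetic manifolds}, Duke Math. J. {\bf 165} (2016), 1629--1693.
\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, {\it The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu {\bf 12} (2013), 391--447.
\bibitem[BD]{BD} J.F. Brock, N.M. Dunfield, {\it Injectivity radii of hyperbolic integer homology 3-spheres}, Geom. Topol. {\bf 19} (2015), 497--523.
\bibitem[CF]{CF} D. Cooper, D. Futer, {\it Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. {\bf 23} (2019), 241--298.
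\bibitem[Da]{Da} M.W. Davis, {\it The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.
\bibitem[DT]{DT} G. Duchamp, J.-Y. Thibon, {\it Simple orderings for free partially commutative groups}, Internat. J. Algebra Comput. {\bf 2} (1992), 351--355.
\bibitem[EG]{EG} E. Einstein, D. Groves, {\it Relative cubulations and groups with a 2-sphere boundary}, Compos. Math. {\bf 156} (2020), 862--867.
\bibitem[FFL]{FFL} D. Fauser, S. Friedl, C. L\"oh, {\it Integral approximation of simplicial volume of graph manifolds}, Bull. London Math. Soc. {\bf 51} (2019), 715--731.
\bibitem[FS]{FS} S.P. Fisher, P. S\'anchez-Peralta, {\it Division rings for group algebras of virtually compact special groups and 3-manifold groups}, arXiv:2303.08165.
\bibitem[Gi]{Gi} R. Gitik, {\it Ping-pong on negatively curved groups}, J. Algebra {\bf 217} (1999), 65--72.
\bibitem[GM]{GM} D. Groves, J.F. Manning, {\it Hyperbolic groups acting improperly}, Geom. Topol. {\bf 27} (2023), 3387--3460.
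\bibitem[Gu]{Gu} Q. Guo, {\it Cofinal towers of hyperbolic link complements with vanishing homology torsion}, arXiv:2608.06601.
\bibitem[HW]{HW} F. Haglund, D.T. Wise, {\it Special cube complexes}, Geom. Funct. Anal. {\bf 17} (2008), 1551--1620.
\bibitem[Hu]{Hu} I. Hughes, {\it Division rings of fractions for group rings}, Comm. Pure Appl. Math. {\bf 23} (1970), 181--188.
\bibitem[JS]{JS} W.H. Jaco, P.B. Shalen, {\it Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. {\bf 21} (1979), no. 220.
\bibitem[Ja]{Ja} A. Jaikin-Zapirain, {\it The universality of Hughes-free division rings}, Selecta Math. (N.S.) {\bf 27} (2021), Paper No. 74.
\bibitem[Ka]{Ka} H. Kammeyer, {\it A counterexample to the determinant approximation conjecture}, arXiv:2609.15567.
\bibitem[Ki]{Ki} D. Kielak, {\it Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. {\bf 33} (2020), 451--486.
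\bibitem[Le1]{Le1} T.T.Q. L\^e, {\it Homology torsion growth and Mahler measure}, Comment. Math. Helv. {\bf 89} (2014), 719--757.
\bibitem[Le2]{Le2} T.T.Q. L\^e, {\it Growth of homology torsion in finite coverings and hyperbolic volume}, Ann. Inst. Fourier {\bf 68} (2018), 611--645.
\bibitem[Lu1]{Lu1} W. L\"uck, {\it Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. {\bf 4} (1994), 455--481.
\bibitem[Lu2]{Lu2} W. L\"uck, {\it Approximating $L^2$-invariants and homology growth}, Geom. Funct. Anal. {\bf 23} (2013), 622--663.
\bibitem[MM]{MM} S. Marshall, W. M\"uller, {\it On the torsion in the cohomology of arithmetic hyperbolic 3-manifolds}, Duke Math. J. {\bf 162} (2013), 863--888.
\bibitem[Mi]{Mi} J. Milnor, {\it Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, Boston, 1968, 115--133.
\bibitem[Mu]{Mu} W. M\"uller, {\it The asymptotics of the Ray-Singer analytic torsion of hyperbolic 3-manifolds}, Metric and differential geometry, Progr. Math. {\bf 297}, Birkh\"auser, 2012, 317--352.
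\bibitem[Os]{Os} D. Osin, {\it Peripheral fillings of relatively hyperbolic groups}, Invent. Math. {\bf 167} (2007), 295--326.
\bibitem[Sc]{Sc} P. Scott, {\it Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) {\bf 17} (1978), 555--565.
\bibitem[SS]{SS} P. Susskind, G.A. Swarup, {\it Limit sets of geometrically finite hyperbolic groups}, Amer. J. Math. {\bf 114} (1992), 233--250.
\bibitem[Vi]{Vi} E.B. Vinberg, {\it Discrete groups generated by reflections in Lobachevskii spaces}, Math. USSR-Sb. {\bf 1} (1967), 429--444.
\bibitem[Ya]{Ya} W. Yang, {\it Combination of fully quasiconvex subgroups and its applications}, arXiv:1205.2994.
\end{thebibliography}

\end{document}
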